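\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\def\Ad{\operatorname{Ad}}\def\ad{\operatorname{ad}}\def\tr{\operatorname{tr}}
\def\Op{\operatorname{Op}}\def\supp{\operatorname{supp}}\def\disc{\operatorname{disc}}
\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fr{\mathfrak r}\def\fm{\mathfrak m}
\def\fn{\mathfrak n}\def\fa{\mathfrak a}\def\ft{\mathfrak t}\def\fc{\mathfrak c}
\def\cO{\mathcal O}\def\bbR{\mathbb R}\def\bbC{\mathbb C}\def\bbZ{\mathbb Z}

\begin{document}
\title[Restriction of discrete series]{Restriction of discrete series of almost algebraic groups and Duflo's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

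\begin{abstract}
We prove Duflo's conjecture for every discrete series $\pi$ of a real almost algebraic group and every almost algebraic subgroup $H$. The restriction $\pi|_H$ is admissible exactly when the moment map of the coadjoint orbit of $\pi$ is weakly proper. In that case the orbits of its constituents lie in the image of the moment map, and the multiplicities are given by a formula in volumes of reduced spaces. The main tools are the character formula of Khalgui and Torasso, a symbol calculus with two scales, resolution of singularities, and box spline deconvolution.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The branching problem asks how an irreducible unitary representation $\pi$ of a Lie group $G$ decomposes under a closed subgroup $H$. If $\pi$ is attached to a coadjoint orbit $\cO$, the orbit method suggests reading the answer from the moment map $q\colon\cO\to\fh^*$, $q(\eta)=\eta|_\fh$.

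Following Kobayashi \cite{Ko1}, one calls $\pi|_H$ \emph{admissible} if it is a direct sum of irreducible representations with finite multiplicities. For reductive $G$ and $H$, criteria for admissibility are known; see \cite{Ko1}, \cite{Ko2}, \cite{Ki}. For discrete series, Duflo proposed a geometric description which requires neither group to be reductive. We recall it from \cite[Conjecture 1.1]{LOY}.

\begin{conjecture}\label{C}
Let $G$ be a real almost algebraic group, $H$ an almost algebraic subgroup, and $\pi$ a discrete series of $G$ with orbit $\cO$.
\begin{itemize}
\item[(i)] Admissibility of $\pi|_H$ is equivalent to weak properness of $q$.
\item[(ii)] In the admissible case, every constituent $\sigma$ of $\pi|_H$ comes from a strongly regular orbit $\cO_\sigma\subset q(\cO)$.
\item[(iii)] In the admissible case, the multiplicity of $\sigma$ has a geometric expression through the reduced space $q^{-1}(\cO_\sigma)/H$.
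\end{itemize}
\end{conjecture}

Here a linear form is \emph{strongly regular} if its stabilizer has minimal dimension and, subject to this, the reductive factor of the stabilizer has maximal dimension. Write $\Upsilon_{sr}\subset\fh^*$ for the set of these forms. The map $q$ is \emph{weakly proper} if compact subsets of $q(\cO)\cap\Upsilon_{sr}$ have compact preimages.

For reductive $G$ and $H$, Duflo--Vargas \cite{DVa} and Paradan \cite{P} showed that admissibility is equivalent to properness of $q$, and Paradan proved (ii) and (iii). As noted in \cite{LOY}, this does not settle (i), since weak properness must still be shown to imply properness. For reductive $G$ and compact $H$, Duflo--Vergne \cite{DVe} deduced the multiplicities from the character formula. Beyond reductive pairs, Kouki \cite{Kou1}, \cite{Kou2} treated classes of solvable groups. Liu treated the subgroups $AN$ and $MAN$ of $\mathrm{SU}(2,1)$ \cite{L1} and the subgroup $AN$ of a Hermitian group \cite{L2}. Liu--Yu \cite{LY} and Zhang \cite{Z} treated mirabolic subgroups. Liu--Oshima--Yu \cite{LOY} proved the conjecture for the minimal parabolic subgroup of $\mathrm{Spin}(N,1)$ by computing both the branching laws and the moment maps.

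In this paper we prove Conjecture~\ref{C} for all $G$, $H$ and $\pi$ (Theorem~\ref{T:main}). We also show that the conditions in (i) are equivalent to properness of $q$ over an open set $\Omega\supset\Upsilon_{sr}$, the complement of an explicit hypersurface. For reductive $H$ one has $\Omega=\fh^*$, which answers the question above. Assertion (iii) does not prescribe a formula. We prove it in the sense of \cite{DVe}: multiplicities are finite sums of derivatives of volumes of reduced spaces, and singular values are approached from a generic direction (Theorem~\ref{T:mult}). We do not consider the representations outside the discrete series which are also treated in \cite{LOY}.

The main difficulty is that $q$ need not be proper near the boundary of $\Omega$, so the character of $\pi$ cannot simply be restricted to $H$. We use a one-parameter subgroup of $H$, analogous to Kazhdan's action on a Slodowy slice, which moves points of $\Omega$ to a large distance $T$ from the boundary. There, asymptotically, every point of $\cO$ carries a localized vector of $\pi$. If $q$ is not proper over $\Omega$, we obtain vectors whose frequency along $G$ exceeds any given power of their frequency along $H$. Weak properness excludes such vectors by a volume estimate. Admissibility excludes them by an argument on poles of zeta functions.

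For the multiplicities, the same scaling gives character identities on a reductive subgroup of $H$. They hold at first only near each elliptic element. We propagate them along a compact torus by ordinary differential equations, and then apply the deconvolution method of \cite{DVe}.

Section~\ref{S:pre} recalls the results that we use and describes $\Omega$. Section~\ref{S:loc} constructs localized vectors. Sections~\ref{S:mom} and \ref{S:adm} compare properness over $\Omega$ with weak properness and with admissibility. Section~\ref{S:br} computes the multiplicities, and Section~\ref{S:D} concludes the proof of the conjecture.

\section{Preliminaries}\label{S:pre}

\subsection{Notation and conventions}\label{SS:not}

{\it Groups.} An almost algebraic group is a central covering of an open subgroup of the real points of a linear algebraic group. An almost algebraic subgroup is a closed subgroup whose image is open in the real points of an algebraic subgroup. A discrete series is an irreducible subrepresentation of $L^2(G)$. Its existence forces the center to be compact, so all our coverings are finite.

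Put $b(X,Y)=\tr XY$ in a faithful representation of the algebraic group. An algebraic subalgebra is called \emph{reductive}, resp.\ \emph{toral}, if it is the Lie algebra of a reductive group, resp.\ of an algebraic torus. It is reductive if and only if $b$ is nondegenerate on it. An element $s$ is \emph{elliptic} if it lies in a compact subgroup. A superscript $s$ denotes fixed points, and a subscript $0$ on a group denotes its identity component.

\smallskip
{\it Forms and measures.} For $\eta\in\fg^*$ put $B_\eta(X,Y)=\eta([X,Y])$, and write $G(\eta)$, $\fg(\eta)$ for the stabilizers. The Liouville measure of a symplectic manifold $M^{2n}$ is $\beta_M=|(\omega/2\pi)^n/n!|$. The Fourier transform $\widehat{\ \ }$ has kernel $e^{i\eta(X)}$, and $a\mapsto\check a$ is its inverse. We write $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace norm and the Hilbert--Schmidt norm. The constants $C,k$ may change from line to line.

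\smallskip
{\it Monomial coordinates.} Let $M$ be an open semialgebraic subset of a smooth real variety. Suppose given finitely many rational functions, a rational form of top degree, and a rational map to a projective variety. By Hironaka's theorem there is a smooth compact birational model on which the map is regular and which has the following property. In suitable local coordinates, the functions and the form are monomials times units, and $M$ is a union of orthants up to a null set. We use this as in \cite{A}.

\subsection{Representations attached to strongly regular orbits}

Strongly regular forms make up a dense Zariski open set, and their stabilizer algebras are abelian. For such a form $f\in\fg^*$, let $\widetilde G(f)$ be the metaplectic cover of $G(f)$ defined by $\fg/\fg(f)$. Let $\tau$ be a genuine irreducible unitary representation of $\widetilde G(f)$ on which $\fg(f)$ acts by $if$. It has finite dimension. Duflo attaches to the conjugacy class of $(f,\tau)$, injectively, an irreducible unitary representation $\pi_{f,\tau}$. For $H$ we write $\sigma_{f,\tau}$.

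\begin{fact}[\cite{D1}, \cite{D2}]\label{F:D}
\begin{enumerate}
\item The $\pi_{f,\tau}$ carry the Plancherel measure. The discrete series are those for which $G(f)$ is compact.
\item The image of $P\in S(\fg_\bbC)^G$ under the Duflo isomorphism acts in $\pi_{f,\tau}$ by $P(if)$.
\item Let $\lambda$ be a nontrivial positive algebraic character with kernel $G_1\supset G(f)$, and suppose $f+\bbR\,d\lambda\subset Gf$. Then $\pi_{f,\tau}$ is induced from the representation of $G_1$ attached to $f|_{\fg_1}$ and to the datum extending $\tau$.
\end{enumerate}
\end{fact}

Part (3) is the codimension one case of induction from a coisotropic subgroup satisfying Pukanszky's condition.

For elliptic $s\in G$, let $j_\fg(s,X)$ be the analytic germ on $\fg^s$ with $j_\fg(s,0)=1$ and
\[
j_\fg(s,X)^2=\det\nolimits_{\fg^s}\frac{\sinh(\ad X/2)}{\ad X/2}\cdot
\det\nolimits_{\fg/\fg^s}\frac{\Ad(s)e^{\ad X/2}-e^{-\ad X/2}}{\Ad(s)-1}.
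\]
If $s\in G(f)$, then $\fg/\fg(f)$ is a sum of symplectic planes on which $s$ rotates by angles $\theta_j$. The planes are oriented by the symplectic form, whose sign convention will not matter. A lift $\tilde s\in\widetilde G(f)$ fixes $\sum\theta_j$ modulo $4\pi$. Put
\begin{equation}\label{E:Delta}
\Delta_f(\tilde s)=\prod_{\theta_j\in2\pi\bbZ}e^{i\theta_j/2}\prod_{\theta_j\notin2\pi\bbZ}(e^{-i\theta_j/2}-e^{i\theta_j/2})^{-1}.
\end{equation}
For $\pi=\pi_{f,\tau}$ and $\cO=Gf$, set $c_\pi(s,f)=\Delta_f(\tilde s)\tr\tau(\tilde s)$. By conjugation this defines a locally constant function $c_\pi(s,\cdot)$ on $\cO^s$ for every elliptic $s$. Note that $c_\pi(1,\cdot)=\dim\tau$.

\begin{fact}[\cite{Kh}, \cite{KT}]\label{F:K}
Suppose that $\cO$ is closed. Then $\pi(\varphi)$ is of trace class for all $\varphi\in C_c^\infty(G)$. For elliptic $s$, the character satisfies
\[
j_\fg(s,X)\,\Theta_\pi(s\exp X)=\int_{\cO^s}c_\pi(s,\eta)e^{i\eta(X)}\,d\beta_{\cO^s}(\eta)
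\]
as generalized functions on a neighborhood of $0$ in $\fg^s$ which does not depend on $\pi$.
\end{fact}

\subsection{Coadjoint orbits in $\fh^*$}\label{SS:Om}

Suppose that $\fh(f)$ is toral for some $f$. Call $\xi_0$ \emph{special} if $\fr=\fh(\xi_0)$ is reductive and $\xi_0|_\fr=0$. Special forms exist in $\fh_\bbC^*$ by \cite[\S3]{DKT}; see also \cite[\S2]{MY}. For special $\xi_0$, put $R=H(\xi_0)$, $\fm=\fr^\perp$ and $2d=\dim\fm$. Identify $\fr$ with $\fr^*$ by $b$, and $\fr^*$ with the annihilator of $\fm$. There is a unique $F\in\fm$ with $F\cdot\xi_0=\xi_0$, and by uniqueness it is $R$-invariant. Hence $\gamma(T)=\exp((\log T)F)$ commutes with $R$, and
\begin{equation}\label{E:gam}
\gamma(T)(\xi_0+\nu)=T\xi_0+\nu\qquad(\nu\in\fr^*,\ T>0).
\end{equation}
Regard $\det(tb+B_\xi)$ as a polynomial in $t$ with coefficients in $\bbR[\fh^*]$. Let $p(\xi)$ be its leading coefficient, and put
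\[
\Omega=\{\xi\in\fh^*:p(\xi)\ne0\}.
\]
The polynomial $p$ is homogeneous, and $p(h\xi)=\lambda(h)^{-1}p(\xi)$ with $\lambda(h)=(\det\Ad h)^2$. If $\fh$ is reductive, then $p$ is constant. The next result is a global form of the description of orbits in \cite{DKT}.

\begin{proposition}\label{P:Om}
\begin{enumerate}
\item The special forms in $\fh^*$ make up finitely many orbits. The set $\Omega$ is the disjoint union of the corresponding open sets $H(\xi_0+\fr^*)\cong H\times_R\fr^*$. Both $p(\xi_0+\nu)$ and $\det(B_{\xi_0+\nu}|_\fm)$ are independent of $\nu$.
\item $\Upsilon_{sr}$ consists of the conjugates of the forms $\xi_0+\nu$ with $\nu$ regular semisimple.
\item The invariant functions on $\Omega$ given by $\varrho=b(\nu,\nu)$ and by the discriminant $\disc\nu$ belong to $\bbR[\fh^*][p^{-1}]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Work first over $\bbC$. The forms $b$ and $B_{\xi_0+\nu}$ are block diagonal for $\fr\oplus\fm$. By \eqref{E:gam},
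\[
\det(tb+TB_{\xi_0}+B_\nu)|_\fm=T^{2d}\det(tb+B_{\xi_0}+B_\nu)|_\fm,
\]
where the factor is found by taking $t=0$, $\nu=0$. Letting $T\to\infty$ gives
\begin{equation}\label{E:const}
\det(tb+B_{\xi_0+\nu})|_\fm=\det B_{\xi_0}|_\fm\neq0.
\end{equation}
Thus $(h,\nu)\mapsto h(\xi_0+\nu)$ is a submersion, and its image is Zariski dense. It follows that $\det(tb+B_\xi)$ has degree $\dim\fr$ in $t$, and that $p(\xi_0+\nu)=p(\xi_0)\ne0$.

Let $K(\xi)$ be the coefficient of $t^{-1}$ in the expansion of $(tb+B_\xi)^{-1}$ at $t=\infty$. Its entries lie in $\bbR[\fh^*][p^{-1}]$. By \eqref{E:const}, $K(\xi_0+\nu)$ is $(b|_\fr)^{-1}$ extended by zero. Put $P=K(\xi)b$ and $\xi'=\xi\circ(1-P)$. By density, the following hold whenever $p(\xi)\ne0$: $P$ is a $b$-symmetric projection of rank $\dim\fr$, its image lies in $\fh(\xi')$, and $p(\xi')=p(\xi)$. Computing $\det(tb+B_{\xi'})$ by blocks, we see that $b$ is nondegenerate on $\operatorname{im}P$ and $B_{\xi'}$ is nondegenerate on $\ker P$. So $\xi'$ is special and $\xi\in\xi'+\fh(\xi')^*$.

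Hence $\xi\mapsto\xi'$ is an equivariant retraction of $\Omega$ onto the real special forms, with fibers $\xi_0+\fr^*$. Each orbit is open in this semialgebraic set, so there are finitely many. This proves (1). For (3), $\varrho(\xi)=K(\xi)(\xi,\xi)$, and $p\disc\nu$ is a coefficient of $\det(tb+B_\xi)$.

Since $\fh(\xi_0+\nu)=\fr(\nu)$, generic stabilizers are toral. So $f$ is strongly regular if and only if $\ft=\fh(f)$ is toral. It remains to show that then $p(f)\ne0$. The forms $b$ and $B_f$ pair the $\ft$-weight space $\fh_\alpha$ only with $\fh_{-\alpha}$. Adding $b(X,\cdot)$ to $f$, with $X\in\ft$, replaces $t$ by $t+\alpha(X)$ in this block of $tb+B_f$. Therefore $p$ is constant on $f+b(\ft,\cdot)$. The $H$-saturation of this set is a neighborhood of $f$, so $p(f)\ne0$.
\end{proof}

Let $M$ be a Hamiltonian $H$-space with moment map $q$, and put $Y=q^{-1}(\xi_0+\fr^*)$. Then $Y$ is symplectic, with symplectic orthogonal $\fm\cdot y$ at $y$. It is a Hamiltonian $R$-space with moment map $\nu=q-\xi_0$. By (1),
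\begin{equation}\label{E:prod}
q^{-1}(H(\xi_0+\fr^*))=H\times_RY,\qquad\beta_M=\beta_{H\xi_0}\otimes\beta_Y\ \text{ on this set}.
\end{equation}

\subsection{Reduction to closed orbits}

Keep the hypothesis of \S\ref{SS:Om}. Let $H^\sharp=H\ltimes\bbR E$, where $\Ad(h)E=\lambda(h)^{-1}E$. Write elements of $(\fh^\sharp)^*$ as pairs $(\xi,z)$.

\begin{lemma}\label{L:ext}
Let $\sigma=\sigma_{f,\tau}$. Then $\cO_\sigma^\sharp=\{(\xi,p(\xi)^{-1}):\xi\in Hf\}$ is a closed strongly regular $H^\sharp$-orbit, isomorphic to $Hf$ as a Hamiltonian $H$-space. Moreover $\sigma$ extends to a representation $\sigma^\sharp$ attached to $\cO_\sigma^\sharp$, with the same functions $c_\sigma(s,\cdot)$ for $s\in H$.
\end{lemma}

\begin{proof}
The Hamiltonian vector field of $\log|p|$ is the constant field $\pm d\lambda$. So $p$ and the orbits in $\Omega$ are invariant under translation along $d\lambda$. The group $\exp\bbR E$ acts by such translations. Hence $pz$ is $H^\sharp$-invariant and $\cO_\sigma^\sharp$ is an orbit. It is closed because $Hf$ is closed in $\Omega$.

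The stabilizer of $(f,z)$, $z\ne0$, is $H(f)\times\exp\bbR\,d(pz)$. The element $d(pz)$ is nilpotent, since for $f=\xi_0+\nu$ we have
\[
\Ad\gamma(T)\,(d\log|p|)_f=T^{-1}(d\log|p|)_{\xi_0+\nu/T}\longrightarrow0.
\]
This description holds on a dense open set, so $(f,z)$ is strongly regular. It also shows that $\tau$ extends uniquely, which defines $\sigma^\sharp$. If $\lambda=1$, then $H^\sharp=H\times\bbR$ and we are done. Otherwise, by Fact~\ref{F:D}(3), $\sigma$ is induced from a representation $\sigma_1$ of $\ker\lambda$, and $\sigma^\sharp$ is induced from the representation $\sigma_1\otimes e^{iz}$ of $\ker\lambda\times\bbR$. Thus $\sigma^\sharp|_H=\sigma$.
\end{proof}

\begin{lemma}\label{L:vol}
Let $\Sigma\subset\fg^*$ be a closed invariant semialgebraic set on which the rank of $B_\eta$ is locally constant. Uniformly for orbits $\cO\subset\Sigma$, points $\eta_0\in\cO$ and $L\ge1$,
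\[
\beta_\cO\{|\eta|\le L\}\le CL^k,\qquad\beta_\cO\{|\eta-\eta_0|\le1\}\ge C^{-1}(1+|\eta_0|)^{-k}.
\]
\end{lemma}

\begin{proof}
By the \L ojasiewicz inequality, the nonzero singular values of $B_\eta$ and their inverses are polynomially bounded on $\Sigma$. So we may replace $\beta_\cO$ by Hausdorff measure. The first bound follows from Crofton's formula, since the orbits form a semialgebraic family. For the second, apply the inverse function theorem to $X\mapsto\exp(X)\eta_0$ on a ball of radius $C^{-1}(1+|\eta_0|)^{-k}$ in the Euclidean complement of $\fg(\eta_0)$.
\end{proof}

\section{Localized vectors}\label{S:loc}

In this section $\pi=\pi_{f,\tau}$ has closed orbit $\cO$. We use a two-scale variant of the operator calculus of \cite{NV}. Write $\fg=\fh\oplus\fn$ as vector spaces. Let $\delta$ act by $T^{-1}$ on $\fh$ and by $S^{-1}$ on $\fn$, where
\[
T\longrightarrow\infty,\qquad T\le S\le T^\ell,
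\]
and $\ell$ is arbitrary but fixed. Choose a real even $\chi\in C_c^\infty(\fg)$ with small support, equal to $j=j_\fg(1,\cdot)$ near $0$. For $a$ in $C_c^\infty(\fg^*)$, resp.\ $C_c^\infty(\fh^*)$, put
\begin{align*}
\Op_{T,S}(a)&=\int_\fg\check a(X)\chi(\delta X)\pi(\exp\delta X)\,dX,\\
\Op_T(a)&=\int_\fh\check a(X)\chi(X/T)\pi(\exp(X/T))\,dX.
\end{align*}
These operators have norm at most $C\|\check a\|_{L^1}$.

\begin{lemma}\label{L:calc}
Write $\Op=\Op_{T,S}$.
\begin{enumerate}
\item $\tr\Op(a)=\dim\tau\int_\cO a(\eta\circ\delta)\,d\beta_\cO+O(T^{-\infty})$.
\item If $a'=1$ near $\supp a$, then $\|\Op(a')\Op(a)-\Op(a)\|_1=O(T^{-\infty})$. The same holds for $\Op_T$ in operator norm.
\item $\|\Op(a)\|_2^2\le C\beta_\cO\{\eta:\eta\circ\delta\in\supp a\}+O(T^{-\infty})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the closed graph theorem, $\|\pi(\varphi)\|_1\le C\|\varphi\|_{C^k}$ for $\varphi$ supported in a fixed compact set. Since $S\le T^\ell$, cutting off $\check a$ smoothly at $|X|=T^{1/4}$ changes $\Op(a)$ by $O(T^{-\infty})$ in trace norm. Now (1) follows from Fact~\ref{F:K} and Lemma~\ref{L:vol}.

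The bracket $\delta^{-1}[\delta X,\delta Y]$ has structure constants $O(T^{-1})$, because $\fh$ is a subalgebra and $S\ge T$. Its Campbell--Hausdorff product therefore satisfies $X*Y=X+Y+O(|X||Y|/T)$. After the cutoffs, $\Op(a')\Op(a)$ has the symbol
\begin{gather*}
a''(x)=\iint\check a'(X)\check a(Y)e^{ix(X+Y)}w_x(X,Y)\,dX\,dY,\\
w_x(X,Y)=e^{ix(X*Y-X-Y)}\frac{j(\delta X)j(\delta Y)}{j(\delta(X*Y))}.
\end{gather*}
For $|x|\ge T^{1/4}$, integration by parts in the variable $X*Y$ gives $a''(x)=O(|x|^{-\infty})$. For $|x|\le T^{1/4}$, the function $w_x$ is holomorphic and uniformly bounded on $|X|,|Y|\le T^{1/3}$, and equals $1$ when $X=0$ or $Y=0$. Its Taylor expansion gives, for every $N$,
\[
a''=a'a+\sum_{\alpha,\alpha'\ne0}c_{\alpha\alpha'}(x)\,\partial^{\alpha'}a'\,\partial^\alpha a+O\bigl(T^{-N}(1+|x|)^{-N}\bigr),
\]
a finite sum with bounded coefficients. The remainder contributes $O(T^{k-N})$ in trace norm, with $k$ independent of $N$. This proves (2), and the proof for $\Op_T$ is the same. For (3), take $a'=\bar a$ and apply Fact~\ref{F:K} to $a''$.
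\end{proof}

\begin{lemma}\label{L:vec}
Suppose that, along a sequence of parameters $(T,S)$, there are $\eta\in\cO$ with $\eta\circ\delta\to x$. Then there are smooth unit vectors $v$ such that
\[
\pi(\delta X_1)\cdots\pi(\delta X_r)v-i^rx(X_1)\cdots x(X_r)v\longrightarrow0
\]
for all $X_1,\dots,X_r\in\fg$. In particular $\Op_T(a)v-a(x|_\fh)v\to0$.
\end{lemma}

\begin{proof}
Let $a'=1$ near $x$. Choose $a\ge0$ with $a=1$ near $x$ and $a'=1$ near $\supp a$. Lemmas~\ref{L:calc}(1) and \ref{L:vol} give $\tr\Op(a)\ge T^{-k}$. If $\|\Op(a')\|\le\frac12$, then Lemma~\ref{L:calc}(2) gives $\|\Op(a)\|_1=O(T^{-\infty})$. Hence $\|\Op(a')\|>\frac12$ for large $T$.

Apply this to $a'=a_0((\cdot-x)/\varepsilon)$ with $a_0=1$ near $0$. We get a smooth unit vector $v=\Op(a')v'$ with $\|v'\|\le2$. Put $P=i^rX_1\cdots X_r\in S(\fg_\bbC)$. The invariant vector fields for the product $*$ tend to constant fields. So the expression in the statement is $\Op((P-P(x))a')v'+o(1)$, and its norm is at most $C_P\varepsilon+o(1)$. Let $\varepsilon\to0$ by a diagonal argument. The last assertion follows from $\pi(\exp\delta X)v-e^{ix(X)}v\to0$ by dominated convergence.
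\end{proof}

\section{Properness of the moment map}\label{S:mom}

\subsection{The image of the moment map}

\begin{lemma}\label{L:gen}
Let $\cO$ be a coadjoint $G$-orbit whose stabilizers are compact with abelian Lie algebra. Then $q(\eta)\in\Upsilon_{sr}$ for almost all $\eta\in\cO$.
\end{lemma}

\begin{proof}
As $\Upsilon_{sr}$ is Zariski open, it suffices to find one such point in each component. Choose $\eta$ in the component with $\fc=\fh\cap\fg(\eta)$ of minimal dimension. The action of $H$ is proper, so by the slice theorem $\fc$ acts trivially on $\fg/(\fh+\fg(\eta))$. Thus $[\fc,\fg]=[\fc,\fh]$. The form $B_\eta$ is nondegenerate on this space, because $\fg(\eta)$ centralizes $\fc$.

Near $\eta$, the map $q$ is a submersion of $\cO^\fc$ onto an open subset of $\{\xi\in(\fh^\fc)^*:\xi|_\fc=\eta|_\fc\}$. Add to these forms the characters $b(X,\cdot)$ of $\fh^\fc$, with $X\in\fc$ small. This does not change their stabilizers in $\fh$, and it produces an open set $U\subset(\fh^\fc)^*$. By the nondegeneracy above, $HU$ is open in $\fh^*$, so it meets $\Upsilon_{sr}$. Strong regularity depends only on the stabilizer, and the lemma follows.
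\end{proof}

From now on $\pi$ is a discrete series with orbit $\cO$. Lemma~\ref{L:gen} applies to $q$, and also to $\cO^s\to(\fh^s)^*$ for elliptic $s\in H$. Having noted this, we apply Lemma~\ref{L:ext} to $G$ and \emph{replace $(G,\pi,\cO)$ by $(G^\sharp,\pi^\sharp,\cO^\sharp)$}. This changes neither $\pi|_H$ nor the Hamiltonian $H$-space $\cO$. Thus $\cO$ is closed, $H$ acts properly on it, and $\pi|_H$ is contained in a multiple of $L^2(H)$.

We say that $q$ is \emph{proper over $\Omega$} if the hypothesis of \S\ref{SS:Om} holds and $q^{-1}(\Omega)\to\Omega$ is proper. This implies weak properness, by Proposition~\ref{P:Om}(2). By semialgebraicity it also implies that, for each compact $\mathcal C\subset\Omega$,
\begin{equation}\label{E:Loj}
|\eta|\le CT^k\qquad(\eta\in\cO,\ q(\eta)\in T\mathcal C,\ T\ge1).
\end{equation}

\subsection{From weak properness to properness}

\begin{lemma}\label{L:bad}
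Assume the hypothesis of \S\ref{SS:Om}, and that $q$ is not proper over $\Omega$. Then there is a special $\xi_0$ with the following property. For every $\ell_0\ge1$ there are $\ell$ and sequences $T\to\infty$, $S\in[T^{\ell_0},T^\ell]$, $\eta\in\cO$ such that $\eta\circ\delta\to(\xi_0,\zeta)\in\fh^*\oplus\fn^*$ with $|\zeta|=1$.
\end{lemma}

\begin{proof}
By \eqref{E:prod}, some $Y=q^{-1}(\xi_0+\fr^*)$ contains a sequence $y\to\infty$ with $\nu(y)$ bounded. We have $\|\Ad\gamma(T)^{\pm1}\|\le CT^k$ on $\fg$. Put $T=|y|^{1/(\ell_0+k+1)}$, $\eta=\gamma(T)y$ and $S=|\,\eta|_\fn|$. Use \eqref{E:gam} and pass to a subsequence.
\end{proof}

\begin{proposition}\label{P:wp}
If $q$ is weakly proper, then it is proper over $\Omega$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:gen}, $q(\cO)\cap\Upsilon_{sr}$ is nonempty. For $f$ in this set, $H(f)$ acts properly on the compact fiber $q^{-1}(f)$. Hence $H(f)$ is compact, $\fh(f)$ is toral, and \S\ref{SS:Om} applies.

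Fix $\xi_0$ with $Y\ne\emptyset$. For almost all $y\in Y$, the element $\nu(y)$ is conjugate to a regular element of $\ft^*$, where $\ft$ is a compact Cartan subalgebra of $\fr$. The slice $Y_\ft=\nu^{-1}(\ft^*_{\rm reg})$ is a Hamiltonian space for $\exp\ft$ with finitely many components. On each component, $\nu$ is proper onto its image and is generically a submersion to an affine subspace. By the semialgebraic Sard theorem, outside a null set it is a proper submersion onto a finite union of connected open subsets of that subspace. On each of them the image of $\beta_{Y_\ft}$ has polynomial density \cite{DH}. Hence $\beta_{Y_\ft}\{|\nu|\le L\}\le CL^k$ for $L\ge1$.

Up to a constant, $\nu_*\beta_Y$ is the integral of the measures $\beta_{R_0\mu}$ against $\nu_*\beta_{Y_\ft}$. The orbit $R_0\mu$ meets the ball of radius $L$ only if $|\mu|\le CL$. Its volume in that ball is at most $CL^k$, by homogeneity and the boundedness of Harish-Chandra's invariant integrals \cite{HC}. So $(1+|\nu|^2)^{-k}$ is integrable on $Y$ for large $k$.

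In monomial coordinates, integrability is a finite set of strict inequalities on exponents. It therefore persists after multiplication by a small positive power of $1+|y|^2$. Thus, for some $\varepsilon>0$,
\[
\beta_Y\{|\nu|\le L,\ |y|\ge S\}\le CL^kS^{-\varepsilon}.
\]
Let $\mathcal C$ be a small compact neighborhood of $\xi_0$. Points over $T\mathcal C$ have the form $h\gamma(T)y$, with $h$ bounded and $|\nu(y)|\le CT$. By \eqref{E:prod},
\begin{equation}\label{E:tail}
\beta_\cO\{\eta:q(\eta)\in T\mathcal C,\ |\eta|\ge S/2\}\le CT^kS^{-\varepsilon}.
\end{equation}

If $q$ were not proper over $\Omega$, we could apply Lemma~\ref{L:bad} with $\ell_0>k/\varepsilon$. Take $a=1$ near $(\xi_0,\zeta)$ with small support. Then $\|\Op_{T,S}(a)\|_2\to0$ by \eqref{E:tail} and Lemma~\ref{L:calc}(3). But $\|\Op_{T,S}(a)\|>\frac12$ by the proof of Lemma~\ref{L:vec}, a contradiction.
\end{proof}

\section{Admissibility of the restriction to $H$}\label{S:adm}

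\subsection{Properness implies admissibility}

Put $\Lambda=(1-\sum\pi(X_i)^2)^{1/2}$ for a basis $(X_i)$ of $\fg$. Let $K_\varepsilon=\int_\fg\psi(X)\pi(\exp\varepsilon X)\,dX$, where $\psi$ is a test function with small support and integral $1$. The operator $K_\varepsilon$ is compact and $\|(1-K_\varepsilon)\Lambda^{-1}\|=O(\varepsilon)$, so $\Lambda^{-1}$ is compact. The operators $\pi(h)$ are locally uniformly bounded for the norms $\|\Lambda^{\pm1}\cdot\|$.

\begin{lemma}\label{L:ess}
Suppose that $q$ is proper over $\Omega$, and let $\xi_0$ be special. There is $a\in C_c^\infty(\Omega)$ with $a(\xi_0)=1$ such that the essential norm of $\Op_T(a)$ tends to $0$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the open unit ball of $\fr^*$. Choose $a$ supported in $H(\xi_0+2\mathcal B)$ and equal to $1$ on an open set $U\supset\xi_0+\overline{\mathcal B}$. Put
\[
W_S=(\Lambda/S+S/\Lambda)^{-1},\qquad N(T,S)=\|\Op_T(a)W_S\|.
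\]

By \eqref{E:gam}, finitely many sets $h_i(2U)$ cover $\supp a$. A partition of unity and Lemma~\ref{L:calc}(2) give $a_i\in C_c^\infty(U)$ with
\[
\Op_T(a)=\sum_i\pi(h_i)\Op_{2T}(a_i)\Op_{2T}(a)\pi(h_i)^{-1}+O(T^{-\infty}).
\]
The operators $W_S^{-1}\pi(h_i)^{-1}W_S$ are bounded uniformly in $S$. Hence there is $k_0$ such that, uniformly in all $S\ge1$,
\begin{equation}\label{E:rec}
N(T,S)\le2^{k_0}N(2T,S)+O(T^{-\infty}).
\end{equation}

Next fix a large $\ell>2k_0$ and suppose that $T^\ell\le S\le(2T)^\ell$. Take $a_0\in C_c^\infty(\fn^*)$ equal to $1$ near $0$, and put $Q_L=\Op_{T,L}(a\otimes a_0)$. Integration by parts gives $\|Q_L\Lambda\|\le CL$. Since $X\mapsto\chi(X)\pi(\exp X)\Lambda^{-1}$ is Lipschitz, we have $\|(\Op_T(a)-Q_L)\Lambda^{-1}\|\le C/L$. Moreover
\[
Q_{2L}-Q_L=\Op_{T,L}\bigl(a\otimes(a_0(\cdot/2)-a_0)\bigr)=O(T^{-\infty})\qquad(S^{1/2}\le L\le S^2)
\]
by \eqref{E:Loj} and Lemma~\ref{L:calc}(3). Sum over dyadic $L$, and use $\|\Lambda^{-1}W_S\|\le S^{-1}$ and $\|\Lambda W_S\|\le S$. We get $N(T,S)\le CS^{-1/2}$.

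Given $T_0$ and a large $S$, iterate \eqref{E:rec} from $T_0$ until this range is reached. This gives
\[
N(T_0,S)\le CS^{k_0/\ell-1/2}+O(T_0^{-\infty}).
\]
Let $P_r$ be the spectral projection of $\Lambda$ for $[2^r,2^{r+1})$; it has finite rank. We have shown that $\varepsilon(T)=\limsup_r\|\Op_T(a)P_r\|$ tends to $0$. Also $\|P_{r'}\Op_T(a)P_r\|\le C2^{-|r-r'|}$, by boundedness for the norms $\|\Lambda^{\pm1}\cdot\|$. Summing along diagonals bounds the essential norm by $\sum_{n\in\bbZ}\min(\varepsilon(T),C2^{-|n|})$, which tends to $0$.
\end{proof}

\begin{proposition}\label{P:pa}
If $q$ is proper over $\Omega$, then $\pi|_H$ is admissible.
\end{proposition}

\begin{proof}
Let $\pi'$ be the orthogonal complement of all irreducible subrepresentations of $\pi|_H$ of finite multiplicity. The von Neumann algebra $\pi'(H)''$ contains no nonzero compact operator. Otherwise it would contain a minimal projection of finite rank, giving an irreducible subrepresentation of finite multiplicity. So norm and essential norm agree on this algebra, and $\Op_T(a)\to0$ on $\pi'$ for each $a$ of Lemma~\ref{L:ess}.

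If $\pi'\ne0$, then by Fact~\ref{F:D}(1) it weakly contains some $\sigma=\sigma_{\xi_0+\nu,\tau}$. Apply Lemma~\ref{L:vec} to $\sigma^\sharp$, with $S=T$ and the points $(T\xi_0+\nu,p(T\xi_0)^{-1})$. It shows that the norm of $\Op_T(a)$ in $\sigma$ is at least $1-o(1)$. This is a contradiction.
\end{proof}

\subsection{Admissibility implies properness}

Assume now that $\pi|_H=\bigoplus m(\sigma)\sigma$ is admissible. Each constituent is a discrete series, so \S\ref{SS:Om} applies. The discrete series of $H$ have parameters $(\xi_0+\mu,\tau)$, where $\xi_0$ runs over a finite set, $\mu$ is regular, and $2\mu$ is a weight of a fixed compact Cartan subgroup of $R_0$. For each $\mu$ there are finitely many $\tau$. Hence only finitely many have $|\varrho|\le L$, and $|\disc\mu|$ has a positive lower bound.

\begin{lemma}\label{L:cpt}
There is a semi-invariant $u\in U(\fh_\bbC)$, whose principal symbol is a nonzero multiple of a power of $p$, such that $\pi(\varphi)\pi(u)$ is compact for all $\varphi\in C_c^\infty(H)$.
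\end{lemma}

\begin{proof}
Choose $r\ge1$ such that $p^r\varrho$ is a polynomial. The Duflo isomorphism of $\fh^\sharp$ preserves the degree in $E$. It sends the invariants $pE$ and $p^r\varrho E^r$ to central elements $u_0E$ and $u_1E^r$, with $u_0,u_1\in U(\fh)$. The element $u_0$ is semi-invariant and commutes with $E$. By Fact~\ref{F:D}(2), after rescaling we have
\begin{equation}\label{E:u}
\sigma(u_0)\sigma^\sharp(E)=1,\qquad\sigma(u_1)=\varrho(f)\sigma(u_0)^r
\end{equation}
on the smooth vectors of $\sigma^\sharp$, for all $\sigma=\sigma_{f,\tau}$. Put $u=u_0^r$.

By Fact~\ref{F:K}, $\sigma(\varphi*u)g(i\sigma^\sharp(E))$ is compact for $g\in C_0(\bbR)$. By \eqref{E:u}, $\sigma(\varphi*u)$ has norm $O(L^{-r})$ on the spectral subspace $|\sigma^\sharp(E)|\ge L$. Thus $\sigma(\varphi*u)$ is compact. Its norm is at most $\|\varphi*u_1\|_{L^1}/|\varrho(f)|$, which tends to $0$ as $\sigma$ leaves finite sets. The multiplicities are finite, so the lemma follows.
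\end{proof}

\begin{lemma}\label{L:HS}
For each $D\in U(\fg)$ and all large $N$, the operator $\pi(\varphi)\pi(u)^N\pi(D)$ is of trace class for $\varphi\in C_c^\infty(H)$. For supports in a fixed compact set, its trace norm is at most $C\|\varphi\|_{C^k}$.
\end{lemma}

\begin{proof}
By translation, we may suppose that $\varphi$ is supported in a small open neighborhood $U$ of $1$. Put
\[
Z_{\varphi,N}(w)=\int_0^1\varepsilon^{w-1}\|\pi(\varphi)\pi(u)^N\pi(D)K_\varepsilon\|_2^2\,d\varepsilon.
\]
Take $\delta$ with $T=1$, $S=\varepsilon^{-1}$. The maps $(X,X')\mapsto\delta^{-1}\log(\exp X\exp\varepsilon X')$ from $\fh\times\fg$ to $\fg$ are submersions near $0$, and depend smoothly on $\varepsilon\in[0,1]$. So by Fact~\ref{F:K} the squared norm equals
\[
\varepsilon^{-2\deg D}\int_\cO a(\varepsilon,x)\,d\beta_\cO(\eta),\qquad x=(\eta|_\fh,\varepsilon\eta|_\fn),
\]
where $a$ is smooth on $[0,1]$ with values in the Schwartz space.

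Fix $k$ such that $\varepsilon^k(1+|x|^2)^{-k}d\varepsilon\,d\beta_\cO$ has finite mass; this is possible by Lemma~\ref{L:vol}. The function $(1+|x|^2)^ka$ extends smoothly to the product of $[0,1]$ with the sphere $\fg^*\cup\{\infty\}$. Take monomial coordinates on $(0,1)\times\cO$ for this measure, the function $\varepsilon$, and the map $(\varepsilon,x)$. Then $Z_{\varphi,N}$ is a finite sum of integrals over orthants of $\prod y_j^{wk_j+l_j}$ times smooth compactly supported functions, entire in $w$. Here $k_j\ge0$ and $l_j$ are integers, and $l_j\ge0$ when $k_j=0$. Hence $Z_{\varphi,N}$ converges for $\Re w>C$ and continues meromorphically, with poles in $e^{-1}\bbZ$ of order at most $1+\dim\cO$. The constant $C$ and the integer $e$ do not depend on $\varphi$ or $N$.

The integrand defining $Z_{\varphi,N}$ is nonnegative for real $w$. By Landau's theorem, its abscissa of convergence $w_0$, if finite, is a pole, say of order $n$. Order the pairs $(w_0,n)$ lexicographically. Let $\omega_N$ be the maximum of $(0,1)$ and of these pairs for $\varphi\in C_c^\infty(U)$. The $\omega_N$ lie in a finite set.

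We claim that $\omega_N=(w_0,n)>(0,1)$ implies $\omega_{N+1}<\omega_N$. By \cite{DM} and the semi-invariance of $u$, there is a finite sum
\[
\pi(\varphi)\pi(u)^{N+1}=\sum_i\pi(\varphi_i)\pi(u)\cdot\pi(\varphi_i')\pi(u)^N,\qquad\varphi_i'\in C_c^\infty(U).
\]
By Lemma~\ref{L:cpt}, we can approximate $\pi(\varphi_i)\pi(u)$ in norm by finite rank operators whose adjoints take values in smooth vectors. So for every $\kappa>0$,
\[
Z_{\varphi,N+1}(w)\le\kappa\sum_iZ_{\varphi_i',N}(w)+C_\kappa/w\qquad(w>w_0).
\]
Hence $(w-w_0)^nZ_{\varphi,N+1}(w)\to0$ as $w\downarrow w_0$, which proves the claim.

Thus $\omega_N=(0,1)$ for some $N$. Then $wZ_{\varphi,N}(w)$ is bounded as $w\downarrow0$, so the Hilbert--Schmidt norms are bounded along a sequence $\varepsilon\to0$. By Fatou's lemma, $\pi(\varphi)\pi(u)^N\pi(D)$ is Hilbert--Schmidt. This also holds for $D=1$. Factorizing $\varphi$ once more gives trace class for all large $N$. The bound follows from the closed graph theorem.
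\end{proof}

\begin{proposition}\label{P:ap}
If $\pi|_H$ is admissible, then $q$ is proper over $\Omega$.
\end{proposition}

\begin{proof}
Suppose not. Take $\xi_0$ from Lemma~\ref{L:bad} and $a\in C_c^\infty(\fh^*)$ with $a(\xi_0)=1$. By Lemma~\ref{L:HS}, there are $N,k$ such that $\|\Op_T(a)\pi(u)^N\pi(X)\|\le CT^k$ for $X$ in a basis of $\fn$. Use Lemma~\ref{L:bad} with $\ell_0>k$, and choose $X$ with $\zeta(X)\ne0$. Since $p(\xi_0)\ne0$, the vectors of Lemma~\ref{L:vec} satisfy
\[
\|\Op_T(a)\pi(u)^N\pi(X)v\|\ge C^{-1}T^{N\deg u}S
\]
for large $T$. This is a contradiction.
\end{proof}

\section{Branching laws}\label{S:br}

We continue to assume that $\pi|_H=\bigoplus m(\sigma)\sigma$ is admissible.

\subsection{Comparison of characters}

The representation $\Pi=\bigoplus m(\sigma)\sigma^\sharp$ of $H^\sharp$ has the same restriction to $H$ as $\pi$. Fix a special $\xi_0$ and an elliptic $s\in R$. Put
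\[
\vartheta_\pi=c_\pi(s,\cdot)\beta_{\cO^s},\qquad\vartheta_\Pi=\sum_\sigma m(\sigma)c_\sigma(s,\cdot)\beta_{(\cO_\sigma^\sharp)^s}.
\]

\begin{lemma}\label{L:Pi}
The representation $\Pi$ is of trace class. The sum of $m(\sigma_{f,\tau})\dim\tau$ over the $\sigma$ for which $\cO_\sigma^\sharp$ meets the ball of radius $L$ is $O(L^k)$. The total variation of $\vartheta_\Pi$ is tempered, and the sum defining it converges absolutely on Schwartz functions.
\end{lemma}

\begin{proof}
By \eqref{E:u}, $\Pi(\varphi)=\Pi(\varphi*E^{rN})\Pi(u)^N$ for $\varphi\in C_c^\infty(H^\sharp)$. This is of trace class by Lemma~\ref{L:HS}, after integrating over $\bbR E$.

Choose a test function $\psi$ on $\fh^\sharp$ with small support, such that $\hat\psi\ge0$, and $\hat\psi\ge1$ on the unit ball. The character of $\Pi$ is $O((1+|\eta|)^k)$ on $j\psi e^{-i\eta}$. By Fact~\ref{F:K}, the positive measure $\sum m(\sigma)\dim\tau\,\beta_{\cO_\sigma^\sharp}$ is therefore tempered. All the orbits lie in one closed set $\Sigma=\{pz=1,\ |\disc|\ge C^{-1}\}$. The lower bound of Lemma~\ref{L:vol} gives the second assertion. The upper bound for $\Sigma^s$ gives the third, since $|c_\sigma(s,\cdot)|\le C\dim\tau$ and the fixed sets have boundedly many components.
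\end{proof}

The form $\xi_0$ is special for $\fh^s$, with stabilizer $\fr^s$. By \eqref{E:prod}, over $H^s_0(\xi_0+(\fr^s)^*)$ each of $\vartheta_\pi$, $\vartheta_\Pi$ is the product of $\beta_{H^s_0\xi_0}$ with a measure on the fiber. Let $M_s$, resp.\ $N_s$, be the image of this fiber measure in $(\fr^s)^*$. Thus $M_s=\nu_*(c_\pi(s,\cdot)\beta_{Y^s})$. The images of the total variations are tempered, because on the fibers $|\eta|$ is polynomially bounded in terms of $|\nu|$. Put $J_s=j_\fg(s,\cdot)/j_{\fh^\sharp}(s,\cdot)$ on $\fr^s$.

\begin{proposition}\label{P:char}
We have $\widehat M_s=J_s\widehat N_s$ near $0$ in $\fr^s$.
\end{proposition}

\begin{proof}
Choose $\fn$ stable under $s$. Elements $x\in G$ near $s$ can be written uniquely as $e^Wse^{\mathsf X(x)}e^{-W}$ with $W\in(1-\Ad s)\fg$ and $\mathsf X=(\mathsf X_\fh,\mathsf X_\fn)\in\fh^s\oplus\fn^s$ small. The function $\mathsf X_\fn$ vanishes on $H$.

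Let $\varphi$ be a smooth density on $H$ supported near $s$. The differential of $\xi_0\circ\mathsf X$ at $s$ is $\xi_0$. So the principal symbol of $u$ at $d(\xi_0\circ\mathsf X)$ is a nonvanishing function $w$ near $s$. Take $N$ large. With a suitable constant $c\neq0$,
\[
\varphi_T:=c\,T^{-N\deg u}\bigl(e^{-iT\xi_0\circ\mathsf X}w^{-N}\varphi\bigr)*u^N=e^{-iT\xi_0\circ\mathsf X}\bigl(\varphi+O(T^{-1})\bigr),
\]
where the error is in $C_c^\infty$.

Let $S=T^\ell$ with $\ell$ large, and let $\psi\in C_c^\infty(\fn)$ have integral $1$. By Lemma~\ref{L:HS} and Fact~\ref{F:K}, up to an error $O(T^k/S)$ with $k$ independent of $\ell$, the trace of $\pi(\varphi_T)$ equals
\begin{equation}\label{E:I}
\int_\fn\psi(Z)\tr\bigl(\pi(\varphi_T)\pi(e^{Z/S})\bigr)dZ=\int I_T(\eta|_\fh-T\xi_0,\,\eta|_\fn/S)\,d\vartheta_\pi(\eta).
\end{equation}
Here $I_T$ is the Fourier transform of the direct image of
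\[
\varphi_T(h)\,\psi(Z)\,e^{iT\xi_0(\mathsf X_\fh)}j_\fg(s,\mathsf X)^{-1}
\]
under $(h,Z)\mapsto(\mathsf X_\fh,S\mathsf X_\fn)$, with $\mathsf X=\mathsf X(he^{Z/S})$. These maps converge in $C^\infty$ to a submersion. The densities converge too, since $T/S\to0$. So $I_T\to I$ in the Schwartz space, and $I(\cdot,0)$ is the Fourier transform of $\mathsf X_*\varphi/j_\fg(s,\cdot)$.

The region $|q(\eta)-T\xi_0|>T^{1/4}$ contributes $O(T^{-\infty})$ to \eqref{E:I}, as $|\vartheta_\pi|$ is tempered. In the remaining region $\eta|_\fn/S\to0$ uniformly, by \eqref{E:Loj}. There we write
\[
q(\eta)=\exp(W/T)\gamma(T)(\xi_0+\nu),\qquad W\in\fm^s,\ \nu\in(\fr^s)^*.
\]
Then $q(\eta)-T\xi_0$ has size uniformly comparable to $|W|+|\nu|$, and tends to $W\cdot\xi_0+\nu$. The Liouville measure on the base is $T^{-d_s}(c'+o(1))dW$, where $2d_s=\dim\fm^s$. The map $W\mapsto W\cdot\xi_0$ identifies $\fm^s$ with the annihilator of $\fr^s$ in $(\fh^s)^*$. By dominated convergence and Fourier inversion,
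\[
\lim_{T\to\infty}T^{d_s}\tr\pi(\varphi_T)=c''\bigl\langle j_\fg(s,\cdot)^{-1}\widehat M_s,\ (\mathsf X_*\varphi)|_{\fr^s}\bigr\rangle,
\]
where $c''\ne0$ depends only on $H$, $s$ and $\xi_0$.

The same calculation applies to $(H^\sharp,\Pi)$ with $\fn=\bbR E$. Indeed, Lemma~\ref{L:Pi} supplies the character formula, \eqref{E:Loj} is evident on $\{pz=1\}$, and the trace estimate for $D=E$ follows from \eqref{E:u}. Since $\pi(\varphi_T)=\Pi(\varphi_T)$ and $\varphi$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Restriction to a compact torus}

Let $f=\xi_0+\mu_0$ be the parameter of a discrete series of $H$. Fix $s_0\in H(f)$ and put $A=(H(f)^{s_0})_0$. Embed $\fa^*$ in $\fr^*$ by $b$; it contains $\mu_0$. The centralizer of $\fa$ in $\fr$ is $\fh(f)$. So $\fa$ is a compact Cartan subalgebra of $\fr^s$ for every $s\in s_0A$.

Choose $\fn$ stable under $s_0$ and $A$, and split $[\fa,\fn]$ into stable oriented planes. Let $\Phi$ be the list of their $A$-weights. Let $\theta_\alpha(s)$ be the angle of $s$ on the plane of $\alpha$, and let $\Phi_s$ be the sublist where $\theta_\alpha(s)\in2\pi\bbZ$. On $\fa$,
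\begin{equation}\label{E:J}
J_s(X)=\prod_{\alpha\in\Phi_s}\frac{\sin(\alpha(X)/2)}{\alpha(X)/2}\prod_{\alpha\in\Phi\setminus\Phi_s}\frac{\sin((\theta_\alpha(s)+\alpha(X))/2)}{\sin(\theta_\alpha(s)/2)}.
\end{equation}

The measures $M_s$ and $N_s$ are $R^s_0$-invariant and carried by regular elliptic elements. For $M_s$ this follows from Lemma~\ref{L:gen} and from the properness of the action and of $\nu$. Orient $[\fa,\fr^s]$, and let $o_s(\mu)$ be the sign of the Pfaffian of $B_\mu$ on it. For a measure $M=\int\beta_{\cO'}\,dm(\cO')$ on regular elliptic $R_0^s$-orbits, put
\[
M^\flat=\int\Bigl(\sum_{\mu\in\cO'\cap\fa^*}o_s(\mu)\delta_\mu\Bigr)dm(\cO').
\]

\begin{lemma}\label{L:tor}
The distributions $D_s=M_s^\flat$ and $N_s^\flat$ are tempered. Put $F_s=\widehat{N_s^\flat}$.
\begin{enumerate}
\item $\widehat D_s=J_sF_s$ near $0$ in $\fa$.
\item For $0\ne X_0\in\fa$, let $e_s$ be the product of the $\alpha\in\Phi_s$ with $\alpha(X_0)\ne0$. Then $e_s\widehat D_s$ is annihilated by a nonzero polynomial in $\partial_{X_0}$.
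\end{enumerate}
\end{lemma}

Property (2) is of the kind studied by De Concini--Procesi--Vergne \cite{DPV}.

\begin{proof}
We use equivariant differential forms \cite[Chapter 7]{BGV}. Consider a plane of weight $\alpha$ with polar coordinates $(\rho,\theta)$. For an even smooth function $g$ with $g(0)=1$, the form
\[
t_{\alpha,g}(X)=\alpha(X)g(\rho)-dg(\rho)\wedge d\theta
\]
is equivariantly closed. Two such forms differ, up to sign, by the equivariant differential of the smooth form $(g-g_1)d\theta$. Let $t$ be the product of the $t_{\alpha,g}$ over the root planes of $(\fr^s)^*$, with $g$ a Schwartz function.

For a Hamiltonian $R^s_0$-space $(Y',\omega,\nu)$ of dimension $2n$ and $\psi\in\mathcal S(\fa)$, consider the top degree part of
\begin{equation}\label{E:form}
(2\pi i)^{-n}\int_\fa e^{i(\nu(X)+\omega)}\,\nu^*t(X)\,\psi(X)\,dX,
\end{equation}
the sign of $\omega$ being such that $\nu(X)+\omega$ is closed. Since $\nu$ is a Poisson map, this part is $(\Psi\circ\nu)\beta_{Y'}$ for a Schwartz function $\Psi$ independent of $Y'$. Explicitly, $\Psi$ is a sum of products of a polynomial, a derivative of $\hat\psi$, and one factor $g(\rho)$ or $g'(\rho)/\rho$ for each root plane. On a regular elliptic orbit $\cO'$, the localization formula gives
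\begin{equation}\label{E:orb}
\int_{\cO'}\Psi\,d\beta_{\cO'}=\sum_{\mu\in\cO'\cap\fa^*}o_s(\mu)\hat\psi(\mu),
\end{equation}
after multiplying $t$ by a nonzero constant. Thus $M^\flat(\hat\psi)=M(\Psi)$ for every choice of $g$, which proves temperedness.

For (1), take $\psi$ and $\hat g$ with small support. By the Paley--Wiener theorem, $\check\Psi$ has small support. Let $J$ be an invariant polynomial on $\fr^s$. By Harish-Chandra's formula for invariant differential operators on orbital integrals \cite{HC}, \eqref{E:orb} remains true when $\check\Psi$ and $\psi$ are both multiplied by $J$. By Taylor expansion, this also holds for $J_s$. Now evaluate Proposition~\ref{P:char} on $\check\Psi$.

For (2), the function $\nu(X_0)$ is locally constant on the $X_0$-fixed set of $Y^s$. It therefore takes finitely many values there. Let $\hat\psi$ have compact support disjoint from the corresponding hyperplanes, and let $g$ have compact support. Then \eqref{E:form} has compact support on $Y^s$, by properness. Replacing $\psi$ by $e_s\psi$ amounts to inserting the forms $t_{\alpha,1}$ for the planes of $[X_0,\fn^s]^*$, pulled back to $Y^s$. By Stokes' theorem we may replace them by $t_{\alpha,g}$, as $c_\pi(s,\cdot)$ is locally constant.

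A point of $Y^s$ whose components vanish in these planes and in the root planes is fixed by $X_0$. No such point lies over $\supp\hat\psi$. By compactness, the integrand vanishes once $\supp g$ is small enough. So $e_s\widehat D_s$ is the Fourier transform of a tempered distribution supported on finitely many hyperplanes $\mu(X_0)=\text{const}$. This proves (2).
\end{proof}

\subsection{The multiplicity formula}

By definition, $F_s=\sum_\mu n_s(\mu)e^{i\mu}$, where $\mu\in\fa^*$ is regular for $\fr$ and
\[
n_s(\mu)=o_s(\mu)\,\Delta_{\xi_0+\mu}(\tilde s)\sum_\tau m(\sigma_{\xi_0+\mu,\tau})\tr\tau(\tilde s).
\]
The metaplectic cover of $A$ does not depend on $\mu$. So $n_s$ is supported in $\mu_0+\widehat A$, where $\widehat A$ is the weight lattice. For $\tilde s=\tilde s_0\exp X$ we have
\begin{equation}\label{E:n}
n_s(\mu)=\kappa(X)e^{i\mu(X)}n_{s_0}(\mu),\qquad
\kappa(X)=\frac{o_s(\mu)\,\Delta_{\xi_0+\mu}(\tilde s)}{o_{s_0}(\mu)\,\Delta_{\xi_0+\mu}(\tilde s_0)}.
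\end{equation}

The factor $\kappa(X)$ is independent of $\mu$. Indeed, only the planes in $[\fa,\fh]$ contribute to the quotient of the products \eqref{E:Delta}. Their angles depend on $\mu$ only through their orientations. Reversing one orientation changes the sign of the quotient precisely when the plane is fixed by just one of $s,s_0$. The same rule governs the product of the signs of the Pfaffians of $B_{\xi_0+\mu}$ on $[\fa,\fh^s]$ and $[\fa,\fh^{s_0}]$. Up to constants, these signs are $o_s(\mu)$ and $o_{s_0}(\mu)$, because $B_{\xi_0+\mu}$ never degenerates on $\fm$.

\begin{proposition}\label{P:glob}
For every $s\in s_0A$, we have $\widehat D_s=J_sF_s$ on all of $\fa$.
\end{proposition}

\begin{proof}
Suppose not, and let $X_0$ be a point of $\supp(\widehat D_s-J_sF_s)$ of minimal Euclidean norm. By Lemma~\ref{L:tor}(1), $X_0\ne0$. Put $s'=s\exp X_0$. The lists $\Phi_s$ and $\Phi_{s'}$ have the same members vanishing on $X_0$. So by \eqref{E:J}, \eqref{E:n} and Lemma~\ref{L:tor}(1) for $s'$, there is a constant $c$ such that, for small $X$,
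\[
(e_sJ_sF_s)(X_0+X)=c\,(e_{s'}J_{s'}F_{s'})(X)=c\,(e_{s'}\widehat D_{s'})(X).
\]
By Lemma~\ref{L:tor}(2) for $s$ and $s'$, the distribution $e_s(\widehat D_s-J_sF_s)$ is annihilated near $X_0$ by a nonzero polynomial in $\partial_{X_0}$. It vanishes on the open ball $|X|<|X_0|$, whose boundary is transverse to $\partial_{X_0}$ at $X_0$. By uniqueness for ordinary differential equations, it vanishes near $X_0$. As $e_s(X_0)\ne0$, this is a contradiction.
\end{proof}

Let $V\subset\fa^*$ be the span of $\Phi$, with Lebesgue measure normalized by $V\cap\widehat A$. Call $s\in s_0A$ a \emph{vertex} if $\Phi_s$ spans $V$. There are finitely many vertices modulo $\exp V^\perp$. Let $\mathcal V\subset\fa$ be a finite set such that the elements $s_0\exp X$, $X\in\mathcal V$, represent each class once. The function $J_s$ is the Fourier transform of a compactly supported measure $\mathcal B_s$ on $V$. For a vertex, $\mathcal B_s$ has a piecewise polynomial density. Choose $\epsilon\in V$ outside all proper subspaces spanned by members of $\Phi$.

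\begin{lemma}\label{L:dec}
For every function $n$ on $V\cap\widehat A$,
\[
n(0)=\sum_{X\in\mathcal V}\lim_{t\downarrow0}\Bigl(J_s(i\partial)^{-1}\Bigl(\mathcal B_s*\sum_\mu n(\mu)e^{i\mu(X)}\delta_\mu\Bigr)\Bigr)(t\epsilon),\qquad s=s_0\exp X.
\]
The power series $J_s(i\partial)^{-1}$ acts on each polynomial piece of the density.
\end{lemma}

\begin{proof}
For $s_0=1$, this is the Dahmen--Micchelli deconvolution formula in the form of \cite[Theorem 2.2]{DVe}. In general $s_0A$ contains an element of finite order, so we may assume $\theta_\alpha(s_0)=2\pi k_\alpha/N$ with integers $k_\alpha$, $N$. Put $\zeta=e^{2\pi i/N}$. Apply the cited formula to the lattice $(V\cap\widehat A)\times\bbZ$, the list formed by the $(\alpha,k_\alpha)$ and $(0,N)$, and the function $(\mu,l)\mapsto n(\mu)\zeta^{-l}$. At a vertex with last coordinate $z$, the factor belonging to $(0,N)$ is convolved with $\sum_l(z/\zeta)^l\delta_l$. The result is zero if $z\ne\zeta$, and is Lebesgue measure if $z=\zeta$. The terms with $z=\zeta$ give the asserted sum.
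\end{proof}

Near $\mu_0$, the measure $o_s(\mu_0)D_s$ is the Duistermaat--Heckman measure of the slice $\cO^s\cap q^{-1}(\xi_0+\fa^*)$, weighted by $c_\pi(s,\cdot)$. For a vertex $s$, Proposition~\ref{P:glob} shows that it has a piecewise polynomial density on $\mu_0+V$ there. We regard this density as a function $v_s$ on $f+V$. By \cite{DH}, for generic $\xi\in f+V$ near $f$,
\begin{equation}\label{E:v}
v_s(\xi)=\int_{q^{-1}(\xi)^s/A}c_\pi(s,\cdot)\,d\beta.
\end{equation}
The reduced space in \eqref{E:v} is a compact symplectic orbifold. The volume of each component is divided by the order of its generic stabilizer in $A/\exp V^\perp$.

\begin{theorem}\label{T:mult}
Suppose that $\pi|_H$ is admissible, and let $f$ be the parameter of a discrete series of $H$. For every $\tilde s_0\in\widetilde H(f)$,
\begin{equation}\label{E:mult}
\sum_\tau m(\sigma_{f,\tau})\tr\tau(\tilde s_0)=\sum_{X\in\mathcal V}\frac{e^{-if(X)}}{\Delta_f(\tilde s_0\exp X)}\,\lim_{t\downarrow0}\bigl(J_s(i\partial)^{-1}v_s\bigr)(f+t\epsilon),
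\end{equation}
where $s=s_0\exp X$. Thus $m(\sigma_{f,\tau})$ is the inner product of the right side with $\tr\tau$ on the compact group $\widetilde H(f)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{P:glob}, $D_s=\mathcal B_s*\sum n_s(\mu)\delta_\mu$. Apply Lemma~\ref{L:dec} to $n(\mu)=n_{s_0}(\mu_0+\mu)$ and use \eqref{E:n}. We obtain
\[
n_{s_0}(\mu_0)=\sum_{X\in\mathcal V}\frac{o_s(\mu_0)}{\kappa(X)e^{i\mu_0(X)}}\,\lim_{t\downarrow0}\bigl(J_s(i\partial)^{-1}v_s\bigr)(f+t\epsilon).
\]
Substituting the definitions of $n_{s_0}$ and $\kappa$ gives \eqref{E:mult}.
\end{proof}

\section{Verification of Duflo's conjecture}\label{S:D}

We return to the original group $G$.

\begin{theorem}\label{T:main}
Let $G$ be a real almost algebraic group, $H$ an almost algebraic subgroup, and $\pi$ a discrete series of $G$ with coadjoint orbit $\cO$. Let $q\colon\cO\to\fh^*$ be the moment map.
\begin{enumerate}
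\item The following conditions are equivalent:
\begin{itemize}
\item[(a)] $\pi|_H$ is admissible;
\item[(b)] $q$ is weakly proper;
\item[(c)] generic stabilizers in $\fh^*$ are toral, and $q^{-1}(\Omega)\to\Omega$ is proper.
\end{itemize}
If $H$ is reductive, they are equivalent to properness of $q$.
\item Under these conditions, each constituent of $\pi|_H$ is a discrete series attached to a strongly regular orbit contained in $q(\cO)$.
\item Under these conditions, the multiplicities are given in terms of reduced spaces by \eqref{E:v} and \eqref{E:mult}.
\end{enumerate}
\end{theorem}

\begin{proof}
Conditions (a) and (c) are equivalent by Propositions~\ref{P:pa} and \ref{P:ap}. Conditions (b) and (c) are equivalent by Propositions~\ref{P:wp} and \ref{P:Om}(2). For reductive $H$ we have $\Omega=\fh^*$. Statement (3) is Theorem~\ref{T:mult}.

For (2), a constituent embeds in $L^2(H)$, so it is some $\sigma_{f,\tau}$ with $f$ strongly regular. The left side of \eqref{E:mult} is positive at $\tilde s_0=1$. Hence some $v_s$ is nonzero at points arbitrarily close to $f$, and $f$ lies in the closure of $q(\cO)$. By (c), $q(\cO)\cap\Omega$ is closed in $\Omega$. Since $f\in\Omega$, we conclude that $Hf\subset q(\cO)$.
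\end{proof}

\begin{remark}
If $H(f)$ is finite, then $A$ is trivial and \eqref{E:mult} has one term and no derivatives. For connected reductive $G$ it gives
\[
\sum_\tau m(\sigma_{f,\tau})\dim\tau=\int_{q^{-1}(f)}d\beta.
\]
For $AN\subset\mathrm{SU}(2,1)$ this is the volume formula of \cite{L1}.
\end{remark}

\begin{remark}
One cannot replace discrete series by representations which are square integrable modulo the center without modifying the statement. Let $H$ be the Heisenberg group, embedded diagonally in $G=H\times H$, and let $\pi=\rho\boxtimes\bar\rho$ with $\rho$ a Schr\"odinger representation. Then $q(\cO)\cap\Upsilon_{sr}$ is empty, so $q$ is weakly proper. However, $\pi|_H$ has continuous spectrum.
\end{remark}

\end{document}
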